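\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zl}{\mathbf Z_\ell}
\newcommand{\Ql}{\mathbf Q_\ell}
\newcommand{\Qb}{\overline{\mathbf Q}_\ell}
\newcommand{\Fb}{\overline{\mathbf F}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
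\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\title[Linearity of jump loci without arithmeticity]{Linearity of \'etale cohomology jump loci without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic different from $\ell$, we prove that the cohomology jump loci and the Fourier--Mellin nonflat loci of an arbitrary constructible $\ell$-adic complex are finite unions of translates of subtori, on every arithmetic character torus of nonzero weights. This removes the hypothesis that the complex be arithmetic from theorems of Esnault--Kerz and Li, as Esnault and Kerz expected. On a semiabelian variety we show further that the subtori come from algebraic quotient groups, and that each jump locus in the whole character group consists of finitely many translates. The last statement also holds with coefficients in $\Fb$. For both coefficient fields we classify the simple perverse sheaves of Euler characteristic zero. The starting point is a linearity criterion for ideals that have a finite Galois orbit modulo each power of $\ell$.
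\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be an algebraically closed field in which the prime $\ell$ is invertible. Esnault and Kerz \cite{EK21} and Li \cite{Li26} show that the cohomology jump loci of an \emph{arithmetic} $\ell$-adic complex over $F$ are finite unions of torsion translates of subtori. Esnault and Kerz treat character tori of one nonzero weight, and Li allows mixed positive weights. Both proofs use a Frobenius element that preserves the locus. A general complex has no such symmetry. Esnault and Kerz nevertheless expect linearity for every complex, with translates that need not be torsion \cite[end of Section~1.2]{EK21}.

We prove this expectation in the generality of \cite{Li26}. Although a complex need not be arithmetic, each of its reductions modulo $\ell^n$ is defined over a finitely generated field, and we show that this already forces linearity.

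Two questions remain that Galois symmetry alone does not answer. Do the subtori come from algebraic groups? Do finitely many translates suffice on the whole character group, which has infinitely many components? We answer both affirmatively for semiabelian varieties, and hence for smooth proper varieties.

\medskip
\noindent\textbf{Formal linearity modulo powers of $\ell$.}
Let $\pi$ be a finite free $\Zl$-module and let $\cO$ be the ring of integers of a finite extension $E/\Ql$. Put $R_\pi=\cO[[\pi]]$ and $X_\pi=\Hom_{\mathrm{cont}}(\pi,\Qb^\times)$. A submodule $M\subset\pi$ is \emph{primitive} if $\pi/M$ is torsion free. It defines the \emph{subtorus} $H_M\subset X_\pi$ of characters trivial on $M$. Given a subgroup $\Delta\subset\mathrm{GL}(\pi)$, we call an object \emph{periodic} if its $\Delta$-orbit is finite.

\begin{theorem}\label{thm:formal}
Suppose that some $\sigma\in\Delta$ has no root of unity as an eigenvalue. Let $Z\subset X_\pi$ be Zariski closed.
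\begin{enumerate}
\item $Z$ is a finite union of translates $\chi H_M$ with $M$ periodic if and only if, for some $E$, it is the zero set of an ideal $J\subset R_\pi$ such that $J+\ell^nR_\pi$ is periodic for every $n\ge1$.
\item If $Z$ is periodic, it is such a union with all $\chi$ torsion.
\end{enumerate}
\end{theorem}

The size of the orbit in (1) may grow with $n$ at any rate. Part (2) contains \cite[Theorem~3.4]{EK21} and its mixed weight extension in \cite[Section~5.1]{Li26}. It needs neither semisimplicity nor weights.

\medskip
\noindent\textbf{Jump loci of arbitrary complexes.}
Let $X/F$ be separated, connected and of finite type, and let $u:\pi_1(X)\to\pi$ be a continuous surjection. As in \cite{Li26}, $u$ is \emph{arithmetic} if $X$ has a model over a finitely generated field $F_0\subset F$ such that the action of the absolute Galois group $G_{F_0}$ on the maximal abelian pro-$\ell$ quotient of $\pi_1(X)$ descends to $\pi$. A complex is \emph{arithmetic} if, for some model, it comes from a complex over $\overline F_0$ whose isomorphism class is fixed by $G_{F_0}$.

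For $K\in D^b_c(X,\Qb)$ write $K_\chi=K\otimes\cL_\chi$, where $\cL_\chi$ is the rank one local system attached to $\chi$. The jump loci are
\[
\Sigma^{i,(c)}_m(K)=\{\chi\in X_\pi\mid \dim H^i_{(c)}(X,K_\chi)\ge m\},
\]
where $(c)$ stands for either choice of supports. The nonflat locus $\mathrm{NF}^i(K)$ is the set of points at which the $i$-th cohomology module of the Fourier--Mellin transform of $K$ is not flat (Subsection~\ref{ss:fm}).

\begin{theorem}\label{thm:general}
Suppose that $u$ is arithmetic and that $\pi\otimes\Ql$ is mixed with nonzero weights. Let $K\in D^b_c(X,\Qb)$ be arbitrary, and let $Z$ be one of $\Sigma^i_m(K)$, $\Sigma^{i,c}_m(K)$, $\mathrm{NF}^i(K)$.
\begin{enumerate}
\item $Z$ is a finite union of translates $\chi H_M$, where each $M$ is stable under an open subgroup of $G_{F_0}$.
\item If $K$ is arithmetic, the characters $\chi$ can be taken to be torsion.
\end{enumerate}
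\end{theorem}

Part (2) is \cite[Theorem~1.3(1)]{Li26}. Part (1) is new, and gives the expectation of Esnault and Kerz (Remark~\ref{rem:EK}). It fails if weight zero is allowed (Example~\ref{ex:zero}).

\medskip
\noindent\textbf{Algebraic linearity.}
Let $G$ be a semiabelian variety over $F$ and let $\Lambda$ be $\Qb$ or $\Fb$. Put
\[
\widehat TG=\varprojlim_nG[n](F),\qquad \Pi(G)=\Hom_{\mathrm{cont}}(\widehat TG,\Lambda^\times),
\]
where $n$ runs over all positive integers. An \emph{algebraic coset} is a subset $\chi\,\Pi(G/B)\subset\Pi(G)$, where $B\subset G$ is a semiabelian subvariety. It is \emph{proper} if $B\ne0$. The following is our main theorem.

\begin{theorem}\label{thm:main}
Let $K\in D^b_c(G,\Lambda)$ be arbitrary.
\begin{enumerate}
\item For all $i$ and $m$, the set $\{\chi\in\Pi(G)\mid\dim H^i_{(c)}(G,K_\chi)\ge m\}$ is a finite union of algebraic cosets. If $\Lambda=\Qb$ and $K$ is arithmetic, the cosets can be taken to be torsion translates.
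\item For $\Lambda=\Qb$ and $\pi=T_\ell G$, every irreducible component of each of the three loci in Theorem~\ref{thm:general} has the form $\chi H_{T_\ell B}$ for a semiabelian subvariety $B\subset G$.
\item A simple perverse $\Lambda$-sheaf on $G$ has Euler characteristic zero if and only if it is isomorphic to $\cL_\chi\otimes q^*Q[\dim B]$, where $B\neq0$ is a semiabelian subvariety, $q:G\to G/B$ is the quotient map, $Q$ is perverse, and $\chi\in\Pi(G)$.
\end{enumerate}
\end{theorem}

By taking direct images, the theorem applies to any complex on any variety with a morphism to $G$. For a general singular $X$, Theorem~\ref{thm:general} asserts only that the subtori are Galois stable. In the smooth proper case we get the full analogue of the complex structure theorem.

\begin{corollary}\label{cor:proper}
Let $X/F$ be smooth, proper and connected, and let $K\in D^b_c(X,\Lambda)$. The rank one $\Lambda$-local systems $\cL$ with $\dim H^i(X,K\otimes\cL)\ge m$ form a finite union of translates of groups $\Pi(\mathrm{Alb}(X)/B)$, with $B\subset \mathrm{Alb}(X)$ an abelian subvariety.
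\end{corollary}

\medskip
\noindent\textbf{Relation to earlier work.}
Over $\mathbf C$, with coefficients of characteristic zero, the structure of jump loci is due to Green--Lazarsfeld \cite{GL91}, Simpson \cite{Sim93}, Schnell \cite{Sch15} and Budur--Wang \cite{BW20}. For the corresponding case of Theorem~\ref{thm:main}(3), see \cite{KW15,Sch15,LMW21}. In positive characteristic, Gabber and Loeser \cite{GL96} treat $\Qb$-complexes on tori, in part under resolution hypotheses. For $\Qb$-sheaves defined over a finite field, generic vanishing outside finitely many algebraic cosets and Theorem~\ref{thm:main}(3) are due to Weissauer \cite{Wei16} on abelian varieties and to Zurbuchen \cite{Zur26} on semiabelian varieties; see also Forey--Fres\'an--Kowalski \cite{FFK}. For arbitrary perverse sheaves on abelian varieties, with finite or $\ell$-adic coefficients, Roy Choudhury and Shuddhodan \cite{RS26} recently proved generic vanishing with the sharp codimension bound. Their theorems bound the size of the loci, while ours determine their shape.

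We borrow several arguments. Proposition~\ref{prop:chai} is a form of Chai's rigidity theorem \cite{Cha08} for formal tori, and we prove it by his method. Lemma~\ref{lem:betti} extends the Betti number estimate of \cite{RS26} from multiplication maps to general isogenies, by the same method. Lemma~\ref{lem:boundary} is a finite coefficient variant of results in \cite{GL96,FFK}. Lemma~\ref{lem:amplitude} is modelled on \cite{Sch15,LMW21}, and Proposition~\ref{prop:most} adapts the use of convolution powers in \cite{KW15,Wei16}. The principal new steps are the lifting of Chai's theorem to characteristic zero (Proposition~\ref{prop:support}) and generic vanishing along Galois stable subtori that are not algebraic (Theorem~\ref{thm:gv}).

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:formal} and~\ref{sec:galois} prove Theorems~\ref{thm:formal} and~\ref{thm:general}. Section~\ref{sec:gv} proves the vanishing theorem, from which Section~\ref{sec:main} deduces Theorem~\ref{thm:main}.

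\section{Preliminaries on character tori}\label{sec:prelim}

Let $\varpi$ be a uniformizer of $\cO$ and $k$ its residue field. We enlarge $E$ whenever convenient. All functors on sheaves are derived, and Tate twists are omitted.

\subsection{Subtori and their translates}
Write $[\gamma]\in R_\pi^\times$ for the image of $\gamma\in\pi$. A basis $(e_j)$ of $\pi$ identifies $R_\pi$ with the power series ring over $\cO$ in the variables $[e_j]-1$. The ring $\Lambda_\pi=R_\pi\otimes_\cO\Lambda$ is a regular Noetherian domain. For $\Lambda=\Fb$ it is the strict henselization of $k[[\pi]]$. For $\Lambda=\Qb$ it is Jacobson with maximal spectrum $X_\pi$ \cite[Section~3.1]{EK21}, so we identify closed subsets of $X_\pi$ and of $\Spec\Lambda_\pi$.

For $M$ primitive and $\chi:\pi\to\Lambda^\times$ continuous, the ideal
\[
I_{\chi,M}=([\gamma]-\chi(\gamma)\mid\gamma\in M)
\]
is prime of height $\operatorname{rank}M$, and it suffices to let $\gamma$ run through a basis of $M$. For $\Lambda=\Qb$ it defines $\chi H_M$. For $\Lambda=\Fb$ necessarily $\chi=1$. We write $I_M=I_{1,M}$ over any coefficient ring.

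\subsection{Fourier--Mellin transforms}\label{ss:fm}
Let $\mathfrak m$ be the maximal ideal of $R_\pi$. The character $\gamma\mapsto[u(\gamma)]$ defines a rank one local system $\cL_j$ of $R_\pi/\mathfrak m^j$-modules on $X$. For $K\in D^b_c(X,\cO)$ put
\[
\FM_{(c)}(K)=R\varprojlim_jR\Gamma_{(c)}(X,K\Lotimes_\cO\cL_j).
\]
This is a perfect complex over $R_\pi$, and its formation commutes with passage to quotient rings; see \cite[Proposition~4.1]{EK21} and \cite[Section~6.1]{Li26}. The same definition applies over $\cO/\varpi^n$. Extending scalars gives triangulated functors $\FM_{(c)}:D^b_c(X,\Lambda)\to D^b_{\mathrm{coh}}(\Lambda_\pi)$. Twisting $K$ by a character of $\pi$ translates its transform.

For a prime $\fp\subset\Lambda_\pi$ put
\[
h^i_{(c)}(K,\fp)=\dim H^i(\FM_{(c)}(K)\Lotimes\kappa(\fp)),\qquad h^i_{(c)}(K,M)=h^i_{(c)}(K,I_M).
\]
This function of $\fp$ is upper semicontinuous, and at the closed point $\chi$ it equals $\dim H^i_{(c)}(X,K_\chi)$. For either $\Lambda$ we regard $\Sigma^{i,(c)}_m(K)$ as the closed subset of $\Spec\Lambda_\pi$ where $h^i_{(c)}(K,\fp)\ge m$, and $\mathrm{NF}^i(K)$ as the closed subset where $H^i(\FM(K))_\fp$ is not free.

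\subsection{Characters of semiabelian varieties}\label{ss:semiab}
The \'etale parts of the isogenies $[n]$ give a surjection $\pi_1(G)\to\widehat TG$. It is an isomorphism for abelian varieties by the Serre--Lang theorem. The resulting local systems are multiplicative: the pullback of $\cL_\chi$ under the group law $\mu$ is $\cL_\chi\boxtimes\cL_\chi$, and likewise for $\cL_j$. On $G$ we always take $\pi=T_\ell G$, which has weights $-1$ and $-2$, and we write $\Lambda_G=\Lambda_\pi$.

Let $q:G\to G/B$ be the quotient by a semiabelian subvariety. The sequence $0\to\widehat TB\to\widehat TG\to\widehat T(G/B)\to0$ is split exact. For primitive $M\supset T_\ell B$, the projection formula gives
\begin{equation}\label{eq:push}
h^i_c(K,M)=h^i_c(q_!K,M/T_\ell B),\qquad h^i(K,M)=h^i(q_*K,M/T_\ell B).
\end{equation}
We also have
\begin{equation}\label{eq:acyclic}
q_!\cL_\chi=0\qquad\text{for }\chi\notin\Pi(G/B).
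\end{equation}
Indeed, on $B$ the complex $\mu_!(\cL_\chi\boxtimes\Lambda)$ is constant and is also isomorphic to $\cL_\chi\otimes R\Gamma_c(B,\cL_\chi)$. So $R\Gamma_c(B,\cL_\chi)=0$ unless $\cL_\chi|_B$ is trivial.

Write $e(K)$ for the Euler characteristic of $K$, which is the same with or without supports. By a theorem of Deligne \cite{Ill81}, it is unchanged on twisting by a rank one local system that is tame along the boundary of a normal compactification. Now $G$ is an extension of an abelian variety $A$ by a torus $\mathbf T$, and is compactified by a bundle of products of projective lines over $A$. In characteristic $p$, the $p$-part of $\chi$ comes from $A$. Thus $\cL_\chi$ is tame along the boundary, and
\begin{equation}\label{eq:euler}
e(K_\chi)=e(K)\qquad(\chi\in\Pi(G)).
\end{equation}

Finally, a perverse $\Qb$-sheaf $P$ has a perverse $\cO$-model on which $\varpi$ is injective: divide any perverse model by its torsion. The derived reduction $\overline P$ of this model is perverse. We have $e(\overline P)=e(P)$, and semicontinuity on $\Spec R_\pi$ gives
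\begin{equation}\label{eq:reduction}
h^i_{(c)}(P,M)\le h^i_{(c)}(\overline P,M).
\end{equation}

\section{Formal linearity modulo powers of \texorpdfstring{$\ell$}{l}}\label{sec:formal}

In this section $\sigma\in\Delta\subset\mathrm{GL}(\pi)$ has no root of unity as an eigenvalue, and $R=R_\pi$. The condition on $\sigma$ passes to positive powers and to stable submodules and torsion free quotients of $\pi$.

\subsection{Classification of periodic prime ideals in characteristic \texorpdfstring{$\ell$}{l}}

\begin{proposition}[after Chai]\label{prop:chai}
Let $\fp\subset k[[\pi]]$ be a prime ideal fixed by a power of $\sigma$. Then $M=\{\gamma\mid[\gamma]-1\in\fp\}$ is primitive and $\fp=I_M$.
\end{proposition}

\begin{proof}
The set $M$ is a closed subgroup fixed by a power of $\sigma$. It is primitive because $[\ell\gamma]-1=([\gamma]-1)^\ell$. Passing to $\pi/M$, we may assume $M=0$ and $\pi\ne0$, and we must show $\fp=0$. After replacing $\sigma$ by a power, we have $\sigma(\fp)=\fp$ and $\sigma=\exp\xi$ with $\xi\in\ell^2\End(\pi)$ injective. Let $Q=|k|$. Then
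\begin{equation}\label{eq:exp}
\sigma^{Q^n}\equiv1+Q^n\xi\pmod{Q^{2n}\End(\pi)}.
\end{equation}

The local domain $A=k[[\pi]]/\fp$ is not a field. Completing a discrete valuation ring that dominates it gives an injective local $k$-homomorphism $y:A\to\kappa[[t]]$, for some field $\kappa\supset k$. As $A$ is compact, the ideals $y^{-1}(t^n)$ define its topology. Hence $y\otimes y$ embeds $A\mathbin{\widehat\otimes}_kA$ in $(\kappa\otimes_k\kappa)[[s,t]]$. Consider the continuous homomorphisms
\begin{align*}
\Psi&:k[[\pi]]\to A\mathbin{\widehat\otimes}_kA,& [\gamma]&\mapsto[\gamma]\otimes[\xi\gamma],\\
\phi_n&:(\kappa\otimes_k\kappa)[[s,t]]\to\kappa[[t]],& (a\otimes b)s^it^j&\mapsto ab^{Q^n}t^{i+jQ^n}.
\end{align*}
We have $\phi_n\Psi([\gamma])=y([\gamma+Q^n\xi\gamma])$. By \eqref{eq:exp}, the homomorphisms $\phi_n\Psi$ and $y\sigma^{Q^n}$ agree modulo $t^{Q^{2n}}$. So $t^{Q^{2n}}$ divides $\phi_n\Psi(f)$ for $f\in\fp$.

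We claim that $\Psi(f)=0$ for $f\in\fp$. If not, let $c\,s^it^j$ be the nonzero term of $\Psi(f)$ with $j$ minimal and, for this $j$, with $i$ minimal. For $Q^n>i$, the coefficient of $t^{i+jQ^n}$ in $\phi_n\Psi(f)$ is $\phi_n(c)$. Thus $\phi_n(c)=0$ for all large $n$. Write $c=\sum_{\nu=1}^ra_\nu\otimes b_\nu$ with the $b_\nu$ linearly independent over $k$. The Moore determinant $\det(b_\nu^{Q^{n+\mu}})_{1\le\mu,\nu\le r}$ is nonzero, so all $a_\nu$ vanish. This contradiction proves the claim.

The continuous dual of $k[[\pi]]$ is the algebra $C(\pi,k)$ of locally constant functions. Let $D\subset C(\pi,k)$ be the continuous dual of $A$. It contains $1$, and it separates points because $M=0$. Since $\Psi$ factors through $A$, we have $\varphi\cdot(\varphi'\circ\xi)\in D$ for all $\varphi,\varphi'\in D$. So $D$ contains the algebra generated by the functions $\varphi'\circ\xi$. These separate points, as $\xi$ is injective, and therefore generate $C(\pi,k)$. Hence $D=C(\pi,k)$ and $\fp=0$.
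\end{proof}

\begin{lemma}\label{lem:constants}
Let $S$ be the localization of $R$ at the prime $(\varpi)$. An element of $S/\varpi^nS$ fixed by a power of $\sigma$ lies in $\cO/\varpi^n$.
\end{lemma}

\begin{proof}
It suffices to treat $n=1$, since one can then subtract a constant, divide by $\varpi$, and use induction. So let $f=a/b\ne0$ be fixed by a power $\tau$ of $\sigma$, with $a,b$ coprime in the factorial ring $k[[\pi]]$. Then $\tau$ multiplies $a$ and $b$ by the same unit.

Suppose that neither is a unit. Let $k'/k$ be the quadratic extension and take $c\in k'\setminus k$. The ideal $(a-cb)\subset k'[[\pi]]$ is nonzero, proper and fixed by $\tau$. By Proposition~\ref{prop:chai}, a minimal prime over it is generated by some $[\gamma]-1$. This element has coefficients in $k$, so it divides both $a$ and $b$, a contradiction. After inverting $f$ if necessary, we therefore have $f\in k[[\pi]]$.

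View $f$ as a $k$-valued measure on $\pi$, and let $U=\gamma+\ell^j\pi$ be a coset not containing $0$. We may assume $\tau\equiv1\pmod{\ell^j}$. The compact set $(\tau-1)U$ misses $0$, so it misses $\ell^m\pi$ for large $m$. Then every orbit of $\tau$ on $U/\ell^m\pi$ has size a positive power of $\ell$, and so $f(U)=0$. Thus $f$ is a multiple of $[0]=1$.
\end{proof}

\subsection{Residually periodic modules}
The group $\Delta$ acts on isomorphism classes of modules and of complexes over $R/\varpi^n$ by restriction of scalars.

\begin{definition}
A finite $R$-module $N$ is \emph{residually periodic} if the class of $N/\varpi^nN$ is periodic for every $n$. A perfect complex $C$ is \emph{residually periodic} if the class of $C_n=C\Lotimes_RR/\varpi^n$ in $D(R/\varpi^n)$ is periodic for every $n$.
\end{definition}

The two notions agree for modules without $\varpi$-torsion. Write $N_{\mathrm{tf}}$ for the quotient of $N$ by its $\varpi$-power torsion.

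\begin{lemma}\label{lem:operations}
\leavevmode
\begin{enumerate}
\item If a perfect complex $C$ is residually periodic, so are the modules $H^i(C)$.
\item If a finite module $N$ is residually periodic, so are $N_{\mathrm{tf}}$ and the modules $\Ext^j_R(N_{\mathrm{tf}},R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varpi^a$ kill the $\varpi$-power torsion of $H^{i+1}(C)$. In the exact sequences
\[
0\to H^i(C)/\varpi^n\to H^i(C_n)\to H^{i+1}(C)[\varpi^n]\to0,
\]
the transition from $n+a$ to $n$ is surjective on the left and zero on the right. Hence $H^i(C)/\varpi^n$ is the image of $H^i(C_{n+a})\to H^i(C_n)$. This image depends only on $C_{n+a}$.

(2) If $\varpi^a$ kills the $\varpi$-power torsion of $N$, then $N_{\mathrm{tf}}/\varpi^n\simeq\varpi^a(N/\varpi^{n+a}N)$. So $N_{\mathrm{tf}}$ is residually periodic, as a module and as a perfect complex. Duality of perfect complexes commutes with base change, so (1) applies to $R\!\Hom_R(N_{\mathrm{tf}},R)$.
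\end{proof}

\begin{proposition}\label{prop:support}
The support in $X_\pi$ of a residually periodic module $N$ is a finite union of translates $\chi H_M$ with $M$ periodic.
\end{proposition}

\begin{proof}
Let $\fp$ be a minimal prime of the support of $N_{\mathrm{tf}}$, and let $c$ be its height. It suffices to show that the zero set of $\fp$ has the stated form.

\emph{Step 1. A subtorus in the special fibre.}
By Lemma~\ref{lem:operations}, we may replace $N$ by $\Ext^c_R(N_{\mathrm{tf}},R)_{\mathrm{tf}}$. Since $R$ is regular, the support of this module contains $\fp$ and contains no prime of height less than $c$. As $N$ now has no $\varpi$-torsion, every prime in the support of $N/\varpi N$ has height at least $c+1$.

Let $\fq$ be a minimal prime over $\fp+\varpi R$. It has height $c+1$, so it is minimal in the support of $N/\varpi N$, and hence periodic. By Proposition~\ref{prop:chai}, $\fq=\varpi R+I_M$ with $M$ primitive, periodic and of rank $c$.

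\emph{Step 2. Characteristic polynomials.}
Choose a splitting $\pi=M\oplus\pi'$, and let $S\subset R_\fq$ be the localization of $R_{\pi'}$ at $(\varpi)$. It is a discrete valuation ring with the same residue field as $R_\fq$. The module $N_\fq$ is flat over $S$, and $N_n=N_\fq/\varpi^nN_\fq$ has finite length. So $N_n$ is free over $S/\varpi^n$, of finite rank independent of $n$. For $m\in M$, let $f_{m,n}\in(S/\varpi^n)[T]$ be the characteristic polynomial of $[m]$ on $N_n$. We claim that its coefficients lie in $\cO/\varpi^n$.

Fix $n$. For $m\in M$ we have $[\ell^am]-1\in\fq^{a+1}$, so $\ell^aM$ acts trivially on $N_n$ for some $a$. Choose a power $\tau$ of $\sigma$ such that $\tau(M)=M$, $\tau\equiv1\pmod{\ell^a}$, and $N/\varpi^nN$ has a $\tau$-semilinear automorphism $\phi$. Since $\tau(\fq)=\fq$, the map $\phi$ extends to $N_n$. Let $\tau'$ be the automorphism of $\pi'\simeq\pi/M$ induced by $\tau$. Then
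\[
\tau m-m\in\ell^aM\quad(m\in M),\qquad \tau\gamma-\tau'\gamma\in\ell^aM\quad(\gamma\in\pi').
\]
Thus on $N_n$ the map $\phi$ commutes with $[m]$ and is $\tau'$-semilinear over $S$. It follows that $\tau'$ fixes the coefficients of $f_{m,n}$. Lemma~\ref{lem:constants}, applied to $\pi'$, proves the claim.

\emph{Step 3. Passage to the limit.}
The $f_{m,n}$ are the reductions of a monic polynomial $f_m\in\cO[T]$. By the Cayley--Hamilton theorem and Krull's intersection theorem, $f_m([m])$ kills $N_\fq$. As $N_\fp\ne0$, we get $f_m([m])\in\fp$.

Let $\Lambda=\Qb$, and let $\mathfrak P$ be a minimal prime over $\fp\Lambda_\pi$. It has height $c$. For each $m\in M$ it contains $[m]-\alpha$ for some root $\alpha$ of $f_m$. If $\chi\in X_\pi$ is any zero of $\mathfrak P$, then $\alpha=\chi(m)$. So $\mathfrak P\supset I_{\chi,M}$, and equality holds because the heights agree.
\end{proof}

\subsection{The formal criterion}

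\begin{proof}[Proof of Theorem~\ref{thm:formal}]
(1) Given $J$, apply Proposition~\ref{prop:support} to $R/J$. Conversely, choose $E$ containing the values of the characters $\chi$. Modulo $\ell^n$, each $\chi$ factors through a finite quotient of $\pi$, so $I_{\chi,M}+\ell^nR$ is periodic. Take for $J$ the product of the ideals $I_{\chi,M}$.

(2) For large $E$, the set $Z$ is cut out by the ideal of all elements of $R$ vanishing on it. This ideal is periodic, so (1) applies. Each irreducible component $\chi H_M$ is fixed by a power $\tau$ of $\sigma$. Then $\chi$ is trivial on $(\tau-1)M$, which has finite index in $M$. Extending $\chi|_M$ trivially on a complement of $M$ gives a torsion point of $\chi H_M$.
\end{proof}

\section{Galois periodic character loci}\label{sec:galois}

Let $X$ and $u$ be as in Theorem~\ref{thm:general}, and let $\Delta$ be the image of $G_{F_0}$ in $\mathrm{GL}(\pi)$. Since the weights are nonzero, $\Delta$ contains a Frobenius element $\sigma$ none of whose eigenvalues has complex absolute value $1$. So Section~\ref{sec:formal} applies. The stabilizer of a submodule $M$ is closed, so $M$ is periodic exactly when its stabilizer in $G_{F_0}$ is open.

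The group $\mathrm{Aut}(F/F_0)$ acts on the scheme $X$, and it acts on $\pi$ through $G_{F_0}$. If $F_1\subset F$ is finitely generated over $F_0$, then $F_1\cap\overline F_0$ is finite over $F_0$. Hence the image of $\mathrm{Aut}(F/F_1)$ in $G_{F_0}$ has finite index. In particular, enlarging $F_0$ does not affect periodicity.

\begin{lemma}\label{lem:descent}
For $K\in D^b_c(X,k)$, the class of $\FM_{(c)}(K)$ is periodic. For $K\in D^b_c(X,\cO)$, the complex $\FM_{(c)}(K)$ is residually periodic.
\end{lemma}

\begin{proof}
By base change, it suffices to show that $\FM_{(c)}(K)\in D(R_\pi/\varpi^n)$ is periodic when $K$ is a bounded complex of flat constructible sheaves of $\cO/\varpi^n$-modules. Such a complex is given by finitely many data of finite presentation, so it descends to a finitely generated extension $F_1\subset F$ of $F_0$. For $g\in\mathrm{Aut}(F/F_1)$ we then have $g^*K\simeq K$. The system $(g^*\cL_j)_j$ is obtained from $(\cL_j)_j$ by twisting the module structure by the automorphism that $g$ induces on $\pi$. Pullback along $g$ therefore identifies $\FM_{(c)}(K)$ with its twist by this automorphism. These automorphisms form a subgroup of finite index in $\Delta$.
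\end{proof}

\begin{proposition}\label{prop:linear}
Let $\Lambda$ be $\Qb$ or $\Fb$ and let $K\in D^b_c(X,\Lambda)$. Every irreducible component of $\Sigma^{i,(c)}_m(K)$ or $\mathrm{NF}^i(K)$ is defined by an ideal $I_{\chi,M}$ with $M$ periodic.
\end{proposition}

\begin{proof}
For $\Lambda=\Fb$, the loci are periodic by Lemma~\ref{lem:descent}, and Proposition~\ref{prop:chai} applies to their generic points.

For $\Lambda=\Qb$, let $(C^\bullet,d)$ be a bounded finite free complex representing the transform of an $\cO$-model of $K$. The jump locus is cut out by the ideal $J$ of minors of size $\operatorname{rank}C^i-m+1$ of $d^{i-1}\oplus d^i$. This ideal commutes with base change, and over a Noetherian ring it depends only on the class of the complex in the derived category \cite[Section~2]{BW15}. So $R_\pi/J$ is residually periodic by Lemma~\ref{lem:descent}. The nonflat locus is the support in $X_\pi$ of
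\[
\bigoplus_{j>0}\Ext^j_{R_\pi}(H^i(C^\bullet)_{\mathrm{tf}},R_\pi),
\]
because $R_\pi$ is regular. This module is residually periodic by Lemma~\ref{lem:operations}. In both cases we conclude by Proposition~\ref{prop:support}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Part (1) is contained in Proposition~\ref{prop:linear}. If $K$ is arithmetic, the pullback argument in Lemma~\ref{lem:descent} applies to $K$ itself. Then $Z$ is periodic, and Theorem~\ref{thm:formal}(2) gives part (2).
\end{proof}

\begin{remark}\label{rem:EK}
In \cite[Section~1.2]{EK21}, $X$ is smooth and proper or a torus, and $\pi$ is any free $\Zl$-quotient of $\pi_1(X)$. Theorem~\ref{thm:general} applies to the maximal such quotient. The jump loci for $\pi$ are obtained by intersecting with a subtorus $H_{M'}$. Each $\chi H_M\cap H_{M'}$ is a finite union of translates of $H_{M''}$, where $M''$ is the saturation of $M+M'$. This proves the expectation as stated there.
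\end{remark}

\section{Generic vanishing along irrational subtori}\label{sec:gv}

Let $G$ be a semiabelian variety, with maximal torus $\mathbf T$ and abelian quotient $A$.

\begin{definition}
A primitive submodule $M\subset T_\ell G$ is \emph{irrational} if it is periodic and does not contain $T_\ell B$ for any nonzero semiabelian subvariety $B\subset G$. In particular, $M=0$ is irrational.
\end{definition}

\begin{theorem}\label{thm:gv}
Let $M\subset T_\ell G$ be irrational.
\begin{enumerate}
\item For every perverse $\Lambda$-sheaf $P$ on $G$ and every $i\ne0$, one has $h^i_{(c)}(P,M)=0$.
\item The functor $\omega(P)=H^0(\FM_{(c)}(P))_{I_M}$ is exact on perverse sheaves, and $\omega(P)$ is free of rank $e(P)$. For $K\in D^b_c(G,\Lambda)$,
\[
H^i(\FM_{(c)}(K))_{I_M}=\omega(\pH^iK),\qquad h^i_{(c)}(K,M)=e(\pH^iK).
\]
\end{enumerate}
\end{theorem}

For given $G$ and $M$, part (2) follows from part (1). Indeed, a perfect complex over a local ring whose fibre lies in degree zero is a free module, so the localized transform is $t$-exact. Note that (2) includes the inequality $e(P)\ge0$.

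To prove (1), we show that the covers of $A$ attached to $M$ carry very small ample classes, and that such covers have little cohomology outside degree zero.

\subsection{Isogenies with small ample classes}

\begin{lemma}\label{lem:betti}
Let $A$ be an abelian variety of dimension $g\ge1$, with an ample class $L$, and let $P$ be a perverse $k$-sheaf on $A$. There is a constant $C$ with the following property. If $\phi:A'\to A$ is an \'etale isogeny, $L'$ is very ample on $A'$, and $\epsilon\phi^*L-L'$ is ample for some $0<\epsilon\le1$, then
\[
\sum_{i\ne0}\dim H^i(A',\phi^*P)\le C\epsilon\deg\phi.
\]
\end{lemma}

\begin{proof}
We use the following results of Beilinson and Saito \cite[Theorems~7.6 and~7.13, Section~8]{Sai17}. A constructible complex $K$ on a smooth projective variety $Y$ of dimension $n$ has a singular support $SS(K)\subset T^*Y$, which is conical of pure dimension $n$, and a characteristic cycle $CC(K)$ supported on it. Both commute with \'etale pullback. The intersection number of $CC(K)$ with the zero section is the Euler characteristic of $K$. A closed immersion $h:Y'\to Y$ of smooth varieties is \emph{properly transversal} to $SS(K)$ if $SS(K)|_{Y'}$ has pure dimension $\dim Y'$ and contains no nonzero conormal vector. In that case $CC(h^*K)$ is, up to sign, the image in $T^*Y'$ of the restriction of $CC(K)$, and $h^!K\simeq h^*K[-2\operatorname{codim}Y']$.

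A general hyperplane section of $Y\subset\mathbf P^N$ is properly transversal to any given closed cone of pure dimension $n$ in $T^*Y$. Indeed, the projectivized cone has dimension $n-1$, and each of its points excludes a family of hyperplanes of dimension $N-n$. Moreover, a general hyperplane does not contain the base of any component. So general members of $|L'|$ cut out smooth subvarieties $A'=Y_0\supset Y_1\supset\dots\supset Y_g$, with $Y_j$ of codimension $j$, each properly transversal to $SS(\phi^*P)$. The complexes $P_j=\phi^*P|_{Y_j}[-j]$ are perverse, because $P_{j+1}=h^*P_j[-1]\simeq h^!P_j[1]$ for $h:Y_{j+1}\to Y_j$.

Let $e_j$ be the Euler characteristic of $P_j$ and $b_j$ the sum of its Betti numbers, with $b_{g+1}=0$. By Artin vanishing on $Y_j\setminus Y_{j+1}$, the group $H^i(Y_j,P_j)$ embeds in $H^{i+1}(Y_{j+1},P_{j+1})$ for $i<0$. For $i>0$ it is a quotient of $H^{i-1}(Y_{j+1},P_{j+1})$. Hence
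\[
\sum_{i\ne0}\dim H^i(Y_j,P_j)\le2b_{j+1},\qquad b_j\le|e_j|+4b_{j+1}.
\]
It therefore suffices to bound $|e_j|$ by a constant times $\epsilon\deg\phi$ for $1\le j\le g$.

Write $T^*A=A\times V$ and $T^*A'=A'\times V$. Let $\mathbf P$ be the projective completion of $V$, with hyperplane class $\zeta$. Let $\sum_am_aZ_a$ be the closure of $CC(P)$ in $A\times\mathbf P$, and let $Z'_a$ be the inverse image of $Z_a$ in $A'\times\mathbf P$. The closure of the conormal bundle of $Y_j$ in $Y_j\times\mathbf P$ is the zero scheme of the tautological section of $\Omega^1_{Y_j}\otimes\cO_{\mathbf P}(1)$. By transversality it meets no $Z'_a$ at infinity. So $\pm e_j$ is the degree of the top Chern class of this bundle on $\sum_am_aZ'_a|_{Y_j}$. The total Chern class of $\Omega^1_{Y_j}$ is $(1-L')^{-j}$, and thus
\[
\pm e_j=\sum_am_a\sum_{\nu=j}^g\binom{\nu-1}{j-1}\bigl((L')^\nu\zeta^{g-\nu}\cdot Z'_a\bigr).
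\]
The classes $L'$, $\epsilon\phi^*L-L'$ and $\zeta$ are nef on $A'\times\mathbf P$. Consequently
\[
0\le\bigl((L')^\nu\zeta^{g-\nu}\cdot Z'_a\bigr)\le\epsilon^\nu\deg\phi\cdot\bigl(L^\nu\zeta^{g-\nu}\cdot Z_a\bigr).
\]
Since $\nu\ge1$, this gives the required bound.
\end{proof}

We next use the theorem of Tate, Zarhin, Mori and Faltings \cite{Tat66}, \cite[Chapter~XII]{MB85}, \cite[Chapter~VI]{FW84}. For an abelian variety over a finitely generated field, it says that the Galois module $V_\ell A=T_\ell A\otimes\Ql$ is semisimple, and that its commutant is spanned over $\Ql$ by endomorphisms of $A$.

\begin{lemma}\label{lem:small}
Let $M\subset T_\ell A$ be irrational, let $L$ be ample, and let $\epsilon>0$. There are an isogeny $\phi:A'\to A$ of $\ell$-power degree with $\phi(T_\ell A')\supset M$, and a very ample class $L'$ on $A'$, such that $\epsilon\phi^*L-L'$ is ample.
\end{lemma}

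\begin{proof}
Let $\mathcal E=\End(A)$, and consider the group
\[
\mathcal E_M=\{a\in\mathcal E[1/\ell]\mid a(M)\subset T_\ell A\}\supset\mathcal E.
\]
We claim that $\mathcal E_M$ is dense in $\mathcal E\otimes\mathbf R$. Otherwise its image in the compact torus $(\mathcal E\otimes\mathbf R)/\mathcal E$ is killed by a nontrivial character. This gives a nonzero linear form $\lambda:\mathcal E\otimes\mathbf Q\to\mathbf Q$ with $\lambda(\mathcal E_M)\subset\mathbf Z$.

Since $M$ is periodic, the theorem just quoted provides $f\in\mathcal E\otimes\Ql$ with kernel $M\otimes\Ql$. For $a\in\mathcal E\otimes\Ql$, write $af=a_1+a_2$ with $a_1\in\mathcal E[1/\ell]$ and $a_2\in\mathcal E\otimes\Zl$. On $M$ we have $a_1=-a_2$, so $a_1\in\mathcal E_M$ and $\lambda(af)\in\Zl$. As $a$ can be scaled, $\lambda(af)=0$ for all $a$. The trace form of the semisimple algebra $\mathcal E\otimes\mathbf Q$ is nondegenerate, so $\lambda(x)=\operatorname{Tr}(xy)$ for some nonzero $y\in\mathcal E\otimes\mathbf Q$. It follows that $fy=0$. The image of an integral multiple of $y$ is then a nonzero abelian subvariety whose Tate module lies in $M$. This contradiction proves the claim.

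The map $a\mapsto a^*L$ extends to a quadratic map $\mathcal E\otimes\mathbf R\to\mathrm{NS}(A)\otimes\mathbf R$. The invertible $a$ for which $\epsilon L-3a^*L$ is ample form an open set, which contains the small nonzero scalars. Choose $a\in\mathcal E_M$ in this set. Let $\phi:A'\to A$ be the isogeny of $\ell$-power degree with $\phi(T_\ell A')=T_\ell A\cap a^{-1}(T_\ell A)$. This lattice contains $M$. The element $a\phi\in\Hom(A',A)[1/\ell]$ is integral on $\ell$-adic Tate modules, so it is an isogeny. Then $(a\phi)^*L$ is ample, and $L'=3(a\phi)^*L$ is very ample by Lefschetz's theorem.
\end{proof}

\subsection{The toric part}

\begin{lemma}\label{lem:kummer}
If $M\subset T_\ell G$ is irrational, so is the saturation $M_A$ of its image in $T_\ell A$.
\end{lemma}

\begin{proof}
Clearly $M_A$ is periodic. Suppose it contains the Tate module of a nonzero abelian subvariety. Replace $G$ by the inverse image of that subvariety, and $M$ by its intersection with the new $T_\ell G$. Then $A\ne0$ and $W=M\otimes\Ql$ surjects onto $V_\ell A$. Put $W_0=W\cap V_\ell\mathbf T$. Enlarge $F_0$ so that $W$ is Galois stable and $\mathbf T$ is split.

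The extension $G$ is classified by a homomorphism $c:X^*(\mathbf T)\to A^\vee(F_0)$. An element $x$ of $X^*(\mathbf T)\otimes\Ql=\Hom(V_\ell\mathbf T,V_\ell\mathbf G_m)$ pushes $V_\ell G$ out to an extension of $V_\ell A$ by $V_\ell\mathbf G_m$. Up to sign, its class is the image of $c(x)$ under the Kummer map
\[
A^\vee(F_0)\otimes\Ql\longrightarrow H^1(G_{F_0},V_\ell A^\vee).
\]
This map is injective, since $A^\vee(F_0)$ is finitely generated by the Mordell--Weil--N\'eron theorem. If $x$ kills $W_0$, the image of $W$ splits the pushout, so $x\in\ker(c)\otimes\Ql$. Dually, the largest subtorus of $\mathbf T$ killed by $\ker(c)$ has its Tate module in $W_0$. This subtorus is trivial because $M$ is irrational. Hence $c$ has finite image.

It follows that $G$ contains an abelian subvariety $B$ mapping isogenously to $A$. The map $V_\ell B\to V_\ell G/W\simeq V_\ell\mathbf T/W_0$ is equivariant for an open subgroup of $G_{F_0}$. Its source has weight $-1$ and its target has weight $-2$, so it vanishes. Thus $T_\ell B\subset M$, a contradiction.
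\end{proof}

\begin{lemma}\label{lem:boundary}
Let $M\subset T_\ell G$ be irrational and let $K\in D^b_c(G,k)$. The map $\FM_c(K)\to\FM(K)$ becomes an isomorphism after localization at $I_M$.
\end{lemma}

\begin{proof}
Let $\Phi(K)$ be the localized cone, computed as cohomology of the boundary of a compactification of $G$. Then $\Phi$ is a triangulated functor and preserves $D^{\ge0}$ for the standard $t$-structures.

First let $K=f_*k$, where $f:U\to G$ is proper and $U$ is the complement of a strict normal crossings divisor $\bigcup_\nu D_\nu$ in a smooth projective scheme $\overline U$. Let $O_\nu$ be the strict henselization of $\overline U$ at the generic point of $D_\nu$, with uniformizer $z$. Since $A$ is proper and $G\to A$ is smooth, the point of $G(\operatorname{Frac}O_\nu)$ given by $f$ is the product of a point of $G(O_\nu)$ and of $\lambda_\nu(z)$, for a cocharacter $\lambda_\nu$ of $\mathbf T$. We have $\lambda_\nu\ne0$, as otherwise properness of $f$ would force $\Spec O_\nu$ to map into $U$. By multiplicativity, the local monodromy of $f^*\cL_j$ around $D_\nu$ is $[\gamma_\nu]$, for a generator $\gamma_\nu$ of $\lambda_\nu(T_\ell\mathbf G_m)$. Since $M$ is irrational, $\gamma_\nu\notin M$. So $\delta=\prod_\nu([\gamma_\nu]-1)$ is not in $I_M$.

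At a point of $D_\nu$, the stalks of the direct images of $f^*\cL_j$ to $\overline U$ are the cohomology groups of the abelian pro-$\ell$ inertia group. They are killed by $[\gamma_\nu]-1$, and they vanish in degrees above $\dim U$. Hence $\delta^{\dim U+1}$ kills the cohomology of the cone of $R\Gamma_c(U,f^*\cL_j)\to R\Gamma(U,f^*\cL_j)$ for every $j$. These groups are finite, so the same holds in the limit. Thus $\Phi(f_*k)=0$.

Now suppose that $\Phi\neq0$. Let $a\ge0$ be minimal such that $H^a\Phi(\mathcal F)\ne0$ for some constructible sheaf $\mathcal F$. Then $\Phi$ maps $D^{\ge0}$ into $D^{\ge a}$. The sheaf $\mathcal F$ embeds in the direct image of $k$ from a scheme finite over $G$ \cite[Expos\'e~IX, Proposition~2.14]{SGA4}. Altering the components of that scheme \cite[Theorem~4.1]{Jon96} gives $f$ as above, together with a map $\mathcal F\to f_*k$ that is injective on $\mathcal H^0$. Its cone $K'$ lies in $D^{\ge0}$. So $\Phi(\mathcal F)\simeq\Phi(K')[-1]$ lies in $D^{\ge a+1}$, a contradiction.
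\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
By \eqref{eq:reduction}, it suffices to prove (1) for a perverse $k$-sheaf $P$.

Suppose first that $G=A\ne0$. Given $0<\epsilon\le1$, choose $\phi$ by Lemma~\ref{lem:small}, and put $\pi'=\phi(T_\ell A')$. The ring $k[[\pi/M]]$ is free of rank $\deg\phi$ over $k[[\pi'/M]]$. Regard $\FM(P)\Lotimes k[[\pi/M]]$ as a perfect complex over the smaller ring. Its closed fibre is $R\Gamma(A',\phi^*P)$, and the $i$-th Betti number of its generic fibre is $\deg\phi\cdot h^i(P,M)$. For $i\ne0$, semicontinuity and Lemma~\ref{lem:betti} give $h^i(P,M)\le C\epsilon$. As $\epsilon$ is arbitrary, $h^i(P,M)=0$.

In general the map $q:G\to A$ is affine, so $q_!P\in{}^p\!D^{\ge0}$ and $q_*P\in{}^p\!D^{\le0}$ \cite[Section~4.1]{BBD82}. By Lemma~\ref{lem:kummer}, the abelian case applies to $M_A$. Together with semicontinuity and \eqref{eq:push}, it gives
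\[
h^i_c(P,M)\le h^i(q_!P,M_A)=0\quad(i<0),\qquad h^i(P,M)\le h^i(q_*P,M_A)=0\quad(i>0).
\]
Finally, $h^i_c(P,M)=h^i(P,M)$ by Lemma~\ref{lem:boundary}.
\end{proof}

\section{Algebraic cohomology jump loci}\label{sec:main}

\subsection{Algebraicity of the subtori}

\begin{proposition}\label{prop:algebraic}
Let $K\in D^b_c(G,\Lambda)$. Every irreducible component of $\Sigma^{i,(c)}_m(K)$ or $\mathrm{NF}^i(K)$ in $\Spec\Lambda_G$ is defined by an ideal $I_{\chi,T_\ell B}$, for a semiabelian subvariety $B\subset G$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:linear}, after twisting $K$ we may assume that the component is defined by $I_M$ with $M$ periodic. Choose $B$ maximal with $T_\ell B\subset M$, and let $q:G\to G/B$ be the quotient map. Then $M'=M/T_\ell B$ is irrational. Put $I=I_{T_\ell B}\subset I_M$. It suffices to show that $I$ belongs to the locus, for then $I=I_M$.

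For the jump loci, \eqref{eq:push} and Theorem~\ref{thm:gv}(2), applied to $M'$ and to $0$, give
\[
h^i_c(K,M)=e(\pH^iq_!K)=h^i_c(K,T_\ell B).
\]
The same holds without supports, using $q_*$.

For the nonflat locus, let $O=(\Lambda_G)_{I_M}$, $C=\FM(K)_{I_M}$, $N=H^i(C)$ and $N_n=H^i(C\Lotimes O/I^n)$. A splitting of $T_\ell B\subset T_\ell G$ identifies $\Lambda_G/I^n$ with $(\Lambda_B/I^n)\otimes_\Lambda\Lambda_{G/B}$. It also defines a rank one local system $\mathcal U_n$ on $G$ over the finite dimensional algebra $\Lambda_B/I^n$. Let $\omega$ be the functor of Theorem~\ref{thm:gv}(2) for $(G/B,M')$. By the projection formula,
\[
N_n=\omega(Q_n),\qquad Q_n=\pH^iq_*(K\otimes\mathcal U_n).
\]
The transition maps between the $N_n$, and the operators $[\gamma]-1$ for $\gamma\in T_\ell B$, are induced by morphisms between the $Q_n$.

By the Artin--Rees lemma, the kernel of $N\to N_n$ lies in $IN$ for large $n$. For $n'\gg n$, the image $N'$ of this map equals that of $N_{n'}\to N_n$. Thus $N/IN=N'/IN'$. Since $\omega$ is exact, this module is the value of $\omega$ on a subquotient of $Q_n$. It is therefore free over $O/I$, say of rank $r$, and there is a surjection $O^r\to N$. If $N_I$ were free, its rank would be $r$. The kernel of $O^r\to N$ would then have rank zero and so vanish, although $N$ is not free. Hence $I\in\mathrm{NF}^i(K)$.
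\end{proof}

\subsection{Perverse sheaves of Euler characteristic zero}

\begin{lemma}\label{lem:amplitude}
Let $P$ be a simple perverse sheaf on $G$ with $e(P)=0$. If $R\Gamma_c(G,P_\psi)\ne0$ for some $\psi\in\Pi(G)$, then $P$ has the form stated in Theorem~\ref{thm:main}(3).
\end{lemma}

\begin{proof}
By \eqref{eq:euler} we may twist $P$ freely. So we may assume that $\FM_c(P)\ne0$ and, by Proposition~\ref{prop:algebraic}, that $I=I_{T_\ell B}$ is a minimal prime of its support. Theorem~\ref{thm:gv} for $M=0$ shows that $B\ne0$. Let $a$ and $t$ be the dimensions of the abelian and toric parts of $B$, and put $d=a+t$.

The complex $C=\FM_c(P)_I$ has cohomology of finite length over a regular local ring of dimension $c=2a+t$. Let $i_0\le i_1$ be its lowest and highest nonzero degrees. Its fibre is nonzero in degree $i_1$. It is also nonzero in degree $i_0-c$, where it equals $\operatorname{Tor}_c(H^{i_0}(C),\kappa(I))$, the socle of $H^{i_0}(C)$.

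On the other hand, the fibre has dimension $e(\pH^iq_!P)$ in degree $i$. The map $q$ is an affine map of relative dimension $t$ followed by a proper map of relative dimension $a$. So $q_!P$ has perverse degrees in $[-a,d]$ \cite[Sections~4.1 and~4.2.4]{BBD82}. This interval has length $c$, which forces $i_1=d$ and $\pH^dq_!P\ne0$.

Let $Q$ be a simple quotient of $\pH^dq_!P$. The nonzero map $q_!P\to Q[-d]$ is adjoint to a nonzero map $P\to q^*Q[d]$. The target is simple because $q$ is smooth with connected fibres \cite[Corollaire~4.2.6.2]{BBD82}. So this map is an isomorphism.
\end{proof}

It remains to show that a character $\psi$ as in the lemma always exists.

\begin{lemma}\label{lem:trace}
Let $P$ be a simple perverse $\Fb$-sheaf on an abelian variety $A$. Then $R\Gamma(A,P_\psi)\ne0$ for some $\psi\in\Pi(A)$.
\end{lemma}

\begin{proof}
As $\pi_1(A)=\widehat TA$ is abelian, every local system on $A$ is an iterated extension of the $\cL_\psi$. It therefore suffices to find any local system $\mathcal W$ with $R\Gamma(A,P\otimes\mathcal W)\ne0$.

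On a smooth dense open subset $U$ of its support, $P$ is a shift of an irreducible local system $\mathcal V$. Choose $k$ over which $P$ is defined. Spread out $A$, $U$, $P$ and $\mathcal V$ over $S=\Spec O$, for a normal finitely generated $\mathbf Z[1/\ell]$-algebra $O\subset F$, and denote the models by a subscript $S$. After shrinking $S$, the scheme $U_S$ is smooth over $S$, and $P_S$ is universally locally acyclic over $S$ \cite[Th.\ finitude, Th\'eor\`eme~2.13]{Del77}.

The finite monodromy group of $\mathcal V_S$ acts absolutely irreducibly. By Burnside's theorem it has an element of nonzero trace. By Chebotarev's theorem, this element is the Frobenius of a point of $U_S$ with values in a finite field $\mathbf F$. Let $A_0/\mathbf F$ be the corresponding fibre of $A_S$. The Frobenius trace function $t:A_0(\mathbf F)\to k$ of $P_S$ is then nonzero.

The Lang torsor gives a rank one local system $\mathcal W$ of $k[A_0(\mathbf F)]$-modules on $A_0$ with Frobenius trace $[x]$ at $x$. By the trace formula over this ring \cite[Rapport, Th\'eor\`eme~4.10]{Del77}, Frobenius has trace $\sum_xt(x)[x]\ne0$ on $R\Gamma(A_{0,\overline{\mathbf F}},P_S\otimes\mathcal W)$. So this complex is nonzero. Since $A_S$ is proper, $\mathcal W$ extends from $A_{0,\overline{\mathbf F}}$ over the strict henselization of $S$. The complex $P_S\otimes\mathcal W$ is locally acyclic there, so it has the same cohomology on the geometric generic fibre $A$.
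\end{proof}

\begin{proposition}\label{prop:conservative}
For every nonzero $K\in D^b_c(G,\Lambda)$ there is $\psi\in\Pi(G)$ with $R\Gamma_c(G,K_\psi)\ne0$.
\end{proposition}

\begin{proof}
We use induction on $g=\dim G$, the case $g=0$ being trivial. Suppose that $G$ has a semiabelian subvariety $B\ne0,G$. The complex $K$ is nonzero on some coset of $B$. The statement for $B$ gives $\chi\in\Pi(G)$ with $q_!K_\chi\ne0$, and the statement for $G/B$ completes the argument.

So let $G$ be $\mathbf G_m$ or a simple abelian variety. We claim that a simple perverse sheaf $P$ with $e(P)=0$ is isomorphic to some $\cL_\chi[g]$. On $\mathbf G_m$, the Grothendieck--Ogg--Shafarevich formula shows that $P[-1]$ is a tame local system, and the claim follows. On a simple abelian variety with $\Lambda=\Fb$, it follows from Lemmas~\ref{lem:amplitude} and~\ref{lem:trace}. For $\Lambda=\Qb$, consider a reduction $\overline P$. Its constituents have nonnegative Euler characteristics with sum zero, so they are shifted local systems by the previous case. Hence $\overline P[-g]$ is a local system, and so is $P[-g]$. The latter has rank one because $\pi_1(G)$ is abelian. This proves the claim.

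If $e(\pH^iK)>0$ for some $i$, then $H^i_c(G,K)\ne0$ by Theorem~\ref{thm:gv}(2) and semicontinuity. Otherwise, by the claim, the cohomology sheaves of $K$ are iterated extensions of local systems $\cL_\chi$. Let $\mathcal H^j(K)$ be the highest nonzero one, and let $\cL_{\psi^{-1}}$ be a quotient of it. Then $H^{j+2g}_c(G,K_\psi)$ surjects onto $H^{2g}_c(G,\Lambda)\ne0$.
\end{proof}

\subsection{Proof of the main theorem}
We say that a statement holds for \emph{most} $\chi\in\Pi(G)$ if it holds outside a finite union of proper algebraic cosets.

\begin{proposition}\label{prop:most}
Let $P$ be a perverse $\Lambda$-sheaf on $G$. For most $\chi$, one has $H^i_c(G,P_\chi)=0$ for all $i\ne0$.
\end{proposition}

\begin{proof}
Let $Q$ be perverse with $e(Q)=0$. Its constituents have Euler characteristic zero, so Lemma~\ref{lem:amplitude} applies to them by Proposition~\ref{prop:conservative}. By \eqref{eq:acyclic}, $R\Gamma_c(G,Q_\chi)=0$ for most $\chi$.

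Now put $r=e(P)$ and $K=\mu_!P^{\boxtimes(r+1)}$, where $\mu:G^{r+1}\to G$ is the sum map. The symmetric group acts on $K$. Let $\alpha=\sum_s\operatorname{sgn}(s)s\in\End(K)$. Multiplicativity and the K\"unneth formula give
\[
\FM_c(K)\simeq\FM_c(P)^{\otimes(r+1)},\qquad R\Gamma_c(G,K_\chi)\simeq R\Gamma_c(G,P_\chi)^{\otimes(r+1)},
\]
compatibly with the permutation actions on cohomology. Apply Theorem~\ref{thm:gv}(2) with $M=0$. It shows that $e(\pH^jK)=0$ for $j\ne0$, and that $\omega(\pH^0K)=\omega(P)^{\otimes(r+1)}$. As $\dim\omega(P)=r$, the element $\alpha$ kills this space. So the image $Q$ of $\pH^0(\alpha)$ has $e(Q)=0$.

For most $\chi$, the twists of $Q$ and of the $\pH^jK$ with $j\neq0$ have no compactly supported cohomology. For such $\chi$ the truncation maps identify $H^*_c(G,K_\chi)$ with $H^*_c(G,(\pH^0K)_\chi)$, and $\alpha$ acts on it as zero. But in any characteristic, $\alpha$ does not kill a tensor product of $r+1$ linearly independent homogeneous vectors. Hence $\sum_i\dim H^i_c(G,P_\chi)\le r$. On the other hand, semicontinuity and \eqref{eq:euler} give $\dim H^0_c(G,P_\chi)\ge h^0_c(P_\chi,0)=r$.
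\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) is contained in Proposition~\ref{prop:algebraic}. In part (3), necessity follows from Lemma~\ref{lem:amplitude} and Proposition~\ref{prop:conservative}. Sufficiency follows from \eqref{eq:acyclic} and \eqref{eq:euler}.

For part (1), Verdier duality reduces us to compact supports. We use induction on $\dim G$. Put $r=e(\pH^iK)$. By Theorem~\ref{thm:gv}(2), \eqref{eq:euler} and semicontinuity, $\dim H^i_c(G,K_\chi)\ge r$ for every $\chi$. Equality holds for most $\chi$, by Proposition~\ref{prop:most} applied to the perverse cohomology sheaves of $K$. So the locus is all of $\Pi(G)$ if $m\le r$. If $m>r$, it lies in finitely many proper cosets $\psi\,\Pi(G/B)$. Its intersection with such a coset is the translate by $\psi$ of the corresponding locus of $q_!K_\psi$ on $G/B$. By induction, this is a finite union of algebraic cosets.

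Finally, let $K$ be arithmetic, and discard any coset contained in another. Let $\chi\,\Pi(G/B)$ be one that remains. Write $\chi=\chi'\chi_\ell$, where $\chi_\ell\in X_{T_\ell G}$ and $\chi'$ has finite order prime to $\ell$. If $\chi H_{T_\ell B}$ lies in a coset $\chi_1\Pi(G/B_1)$, then $T_\ell B_1\subset T_\ell B$. Thus $B_1\subset B$, and $\chi\,\Pi(G/B)$ lies in that coset as well. It follows that $\chi_\ell H_{T_\ell B}$ is an irreducible component of $\Sigma^{i,c}_m(K_{\chi'})$. Since $K_{\chi'}$ is arithmetic, this component contains a torsion point by Theorem~\ref{thm:general}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
The Albanese map $f$ induces a surjection $\pi_1(X)^{\mathrm{ab}}\to\widehat T\mathrm{Alb}(X)$ with finite kernel \cite[Lemma~5]{KL81}. So $\Pi(\mathrm{Alb}(X))$ has finite index in the group of rank one local systems. Apply Theorem~\ref{thm:main}(1) to $f_*(K\otimes\cL)$, with $\cL$ running through coset representatives.
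\end{proof}

\subsection{Examples}

\begin{example}[All algebraic cosets occur]
Let $\iota:B\to G$ be a semiabelian subvariety and let $K=\iota_*\iota^*\cL_{\psi^{-1}}$. Then $H^{2\dim B}_c(G,K_\chi)\ne0$ exactly when $\chi\in\psi\,\Pi(G/B)$. Taking shifts and direct sums, we obtain every finite union of algebraic cosets as a jump locus. So Theorem~\ref{thm:main}(1) characterizes the jump loci. In particular, the translates need not be torsion when $K$ is not arithmetic.
\end{example}

\begin{example}[Periodic subtori need not be algebraic]
On $T_\ell\mathbf G_m^2$ the Galois group acts by scalars. Every primitive submodule of rank one is periodic, but only those of rational slope come from subgroups. Likewise, an ordinary elliptic curve over a finite field has two Frobenius eigenlines when $\ell$ splits in its endomorphism algebra. Theorem~\ref{thm:general} allows these subtori, while Theorem~\ref{thm:main}(2) excludes them.
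\end{example}

\begin{example}[Linearity fails in weight zero]\label{ex:zero}
Li shows that weight zero can produce nontorsion translates for arithmetic complexes \cite[Section~6.4]{Li26}. It can also destroy linearity. Let $X$ be obtained from $\mathbf P^1$ by gluing $0$, $1$ and $\infty$ to a point $x$, and let $\nu$ be the normalization map. The two loops give a quotient $\pi=\Zl^2$ with trivial Galois action.

For a subspace $W\subset\Qb^3=(\nu_*\Qb)_x$, let $\mathcal F_W\subset\nu_*\Qb$ be the subsheaf with stalk $W$ at $x$ and the full stalk elsewhere. It has a nonzero global section exactly when $(1,1,1)\in W$. In suitable coordinates $\chi=(t_1,t_2)$, the local system $\cL_\chi$ corresponds to the line spanned by $(1,t_1^{-1},t_2^{-1})$. For the plane $W=\{v_1+v_2=2v_0\}$ we get
\[
\Sigma^0_1(\mathcal F_W)=\{(t_1,t_2)\in X_\pi\mid t_1+t_2=2\}.
\]
This irreducible curve passes through the identity and is not a subgroup. So it is not a finite union of translates of subtori, even though $\mathcal F_W$ is arithmetic.
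\end{example}

\begin{thebibliography}{LMW21}

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BW15]{BW15} N.~Budur and B.~Wang, \emph{Cohomology jump loci of differential graded Lie algebras}, Compos. Math. 151 (2015).

\bibitem[BW20]{BW20} N.~Budur and B.~Wang, \emph{Absolute sets and the decomposition theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Cha08]{Cha08} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008).

\bibitem[Del77]{Del77} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[EK21]{EK21} H.~Esnault and M.~Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021).

\bibitem[FW84]{FW84} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

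\bibitem[FFK]{FFK} A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[GL96]{GL96} O.~Gabber and F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

\bibitem[GL91]{GL91} M.~Green and R.~Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Ill81]{Ill81} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Jon96]{Jon96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[KL81]{KL81} N.~Katz and S.~Lang, \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. 27 (1981).

\bibitem[KW15]{KW15} T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).

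\bibitem[Li26]{Li26} N.~Li, \emph{Mixed weight formal linearity and $\ell$-adic cohomology jump loci}, arXiv:2611.37184.

\bibitem[LMW21]{LMW21} Y.~Liu, L.~Maxim and B.~Wang, \emph{Perverse sheaves on semi-abelian varieties}, Selecta Math. 27 (2021).

\bibitem[MB85]{MB85} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

\bibitem[RS26]{RS26} A.~Roy Choudhury and K.~V.~Shuddhodan, \emph{Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404.

\bibitem[Sai17]{Sai17} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

\bibitem[Sch15]{Sch15} C.~Schnell, \emph{Holonomic $\mathcal D$-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015).

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome~3, Lecture Notes in Math. 305, Springer, 1973.

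\bibitem[Sim93]{Sim93} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

\bibitem[Tat66]{Tat66} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem[Wei16]{Wei16} R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. 365 (2016).

\bibitem[Zur26]{Zur26} B.~Zurbuchen, \emph{Equidistribution for Tannakian monodromy groups}, arXiv:2602.21878.

\end{thebibliography}

\end{document}
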